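\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\de}{\partial}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\mn}{\sqrt{-1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\II}{\mathcal{I}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A topological K\"ahler criterion]{A topological K\"ahler criterion for compact pluriclosed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Hermitian metric $\omega$ is pluriclosed if the $3$-form $d^c\omega$ is closed. We prove that a compact complex manifold is K\"ahler as soon as this form is exact for some $\omega$. It follows that compact pluriclosed manifolds with $b_3=0$ are K\"ahler, that no complex structure on $S^6$ carries a pluriclosed metric, and that compact untwisted generalized K\"ahler manifolds are K\"ahler.
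\end{abstract}

\maketitle

\section{Introduction}

A Hermitian metric $\omega$ on a complex manifold $M$ is called \emph{pluriclosed} (or SKT) if $\de\db\omega=0$. An equivalent condition is that the real $3$-form
$$H_\omega=-d^c\omega=\mn(\de-\db)\omega,$$
which is the torsion of the Bismut connection \cite{Bi}, is closed. A pluriclosed metric therefore has a class $[H_\omega]\in H^3(M,\mathbb{R})$, and we call it \emph{untwisted} if this class is zero.

On a compact K\"ahler manifold all pluriclosed metrics are untwisted, by the $\de\db$-lemma. For compact surfaces the converse is classical. Pluriclosed metrics always exist on them \cite{Ga}, and are untwisted exactly when $b_1$ is even (see \cite{AG}). That such surfaces are K\"ahler was conjectured by Kodaira. It was proved using the classification by Miyaoka \cite{Mi} and Siu \cite{Si}, and directly by Buchdahl \cite{Bu} and Lamari \cite{La}.

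In higher dimensions there are many compact non-K\"ahler pluriclosed manifolds, but to our knowledge it has remained open whether one of them can be untwisted. The same question arises for the generalized K\"ahler manifolds of \cite{GHR, Gu}, where the known non-K\"ahler examples are twisted (see \cite{AG, FT}). Gualtieri \cite{Gu2} and Cavalcanti \cite{Ca} found Hodge decompositions which give untwisted manifolds some of the cohomological properties of K\"ahler manifolds. We show that they are in fact K\"ahler.

The \emph{Aeppli class} of a pluriclosed metric $\omega_0$ consists of the forms $\omega_0+\mn(\de\ov{\alpha}-\db\alpha)$, with $\alpha$ a smooth $(1,0)$-form.

\begin{theorem}\label{main}
Let $M$ be a compact connected complex manifold of dimension $n\geq 2$, with a pluriclosed metric $\omega_0$. The following are equivalent.
\begin{enumerate}
\item[(i)] $[H_{\omega_0}]=0$ in $H^3(M,\mathbb{R})$.
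\item[(ii)] The volumes $\int_M\omega^n$ of the metrics $\omega$ in the Aeppli class of $\omega_0$ are bounded above.
\item[(iii)] $M$ admits a K\"ahler metric.
\end{enumerate}
\end{theorem}

Condition (i) can be forced by the topology of $M$ alone.

\begin{corollary}\label{cor1}
A compact pluriclosed manifold with $b_3=0$ is K\"ahler. In particular, no complex structure on $S^6$ admits a pluriclosed metric, and a pluriclosed manifold homeomorphic to $\mathbb{CP}^n$ is biholomorphic to $\mathbb{CP}^n$.
\end{corollary}

The last assertion uses the theorem of Hirzebruch-Kodaira \cite{HK} and Yau \cite{Ya} that a K\"ahler manifold homeomorphic to $\mathbb{CP}^n$ is biholomorphic to it.

A \emph{generalized K\"ahler structure} is a Riemannian metric together with two orthogonal complex structures $I,J$ such that the form $H=-d^c_I\omega_I=d^c_J\omega_J$ is closed. It is untwisted if $H$ is exact. Theorem \ref{main} applies to both $I$ and $J$.

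\begin{corollary}\label{cor2}
If a compact manifold $M$ has an untwisted generalized K\"ahler structure, then $(M,I)$ and $(M,J)$ admit K\"ahler metrics.
\end{corollary}

There are several earlier criteria for a pluriclosed manifold to be K\"ahler. Verbitsky \cite{Ve} treated twistor spaces, and Chiose \cite{Ch} treated manifolds bimeromorphic to K\"ahler manifolds. We use Chiose's theorem at the very end. The equation $H_{\omega_0}=db$ with the extra requirement $b^{1,1}=0$ is the Hermitian-symplectic condition of Streets-Tian \cite{ST}. There $\omega_0$ extends to a symplectic form, whose volume bounds the volumes in (ii). For threefolds this is the starting point of the variational approach of Dinew-Popovici \cite{DiP}. That special case is not our subject. In the corollaries above nothing is known about the type of $b$, and no symplectic form is available.

Here is an outline of the proof. The implication (i) $\Rightarrow$ (ii) is proved in Section \ref{volume}. Cavalcanti \cite{Ca} showed that the cohomology of $d+H_\omega\wedge$ has a Hodge decomposition. We prove that the $L^2$ norm on this cohomology depends only on the Aeppli class of $\omega$. Evaluating it on the class of a point, we find that if $H_{\omega_0}=db$ then
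$$\int_M\omega^n\leq\int_M|e^{b}|^2_{\omega_0}\,\omega_0^n$$
for all metrics $\omega$ in the Aeppli class of $\omega_0$.

For (ii) $\Rightarrow$ (iii) we solve a family of quasilinear elliptic systems in the Aeppli class. They are modelled on an implicit time step of the pluriclosed flow \cite{ST}, with the step tending to infinity. (For the flow on manifolds already known to be K\"ahler, see \cite{St2}.) Their solutions are close to being conformally balanced, and a conformally balanced pluriclosed metric on a compact manifold is K\"ahler \cite{IP}. We make two changes to this model. The step is shortened where the metric degenerates, which gives an $L^\infty$ estimate (Section \ref{linfty}). We also add a term which inflates the volume form where the metric is small. This term lets us cut off that region at small cost (Section \ref{integral}) and obtain a K\"ahler current in the limit (Section \ref{final}).

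The second change couples the components of the system at top order, and we have no maximum principle for its first derivatives. Here we borrow the strategy of Tosatti-Weinkove \cite{TW} for the Monge-Amp\`ere equation for $(n-1)$-plurisubharmonic functions, which goes back to Dinew-Ko\l odziej \cite{DK}. The gradient bound is reduced by blow-up to a Liouville theorem on $\mathbb{C}^n$. The Liouville theorem exploits the fact that a bounded subsolution is close to its supremum on most of a large ball. In Section \ref{foe} we carry this out for our system, with an excess decay argument of a standard kind (cf. \cite{Gi}) in place of their induction on the dimension. The positivity of the Hodge dual of $\omega_0\wedge\omega^{n-2}$, which makes the equation of \cite{TW} elliptic, is what gives our added term its good sign.

\section{Preliminaries and Notation}\label{prelim}

Write $\omega_0=\mn g_{i\ov j}dz^i\wedge d\ov z^j$. We write a real $2$-form as
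$$\gamma=\mn\gamma_{i\ov j}dz^i\wedge d\ov z^j-\mn B+\mn\,\ov B,\qquad B=\tfrac12B_{ik}dz^i\wedge dz^k,$$
and call it \emph{admissible} if $d\gamma=0$ and $h_{i\ov j}:=g_{i\ov j}+\gamma_{i\ov j}>0$. Then $\omega=\omega_0+\gamma^{1,1}$ is pluriclosed. For a $(1,0)$-form $\alpha$ put $\DD\alpha=\mn\,d(\ov\alpha-\alpha)$. Its components are
$$(\DD\alpha)_{i\ov j}=\de_{\ov j}\alpha_i+\de_i\ov{\alpha_j},\qquad B=\de\alpha.$$
In particular $\omega$ lies in the Aeppli class of $\omega_0$ when $\gamma$ is exact.

Let $\gamma$ be admissible. Norms without a subscript, the Chern connection $\nabla$ and the Laplacian $\Delta=h^{i\ov j}\de_i\de_{\ov j}$ are those of $h$. Repeated lower indices are summed in a unitary frame, and $A\cdot\rho$ means $A^{i\ov j}\rho_{i\ov j}$. In coordinates, $D$ denotes the Euclidean derivative. We set
\begin{gather*}
T_{ik\ov l}=\de_ih_{k\ov l}-\de_kh_{i\ov l},\qquad \theta_i=h^{k\ov l}T_{ik\ov l},\qquad Q_{i\ov j}=T_{ik\ov l}\ov{T_{jk\ov l}},\qquad |T|^2=\tr_hQ,\\
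R_{i\ov jk\ov l}=-h_{m\ov l}\de_{\ov j}\Gamma^m_{ik},\qquad \Ric(h)_{i\ov j}=-\de_i\de_{\ov j}\log\det h,\qquad S_{k\ov l}=h^{i\ov j}R_{i\ov jk\ov l},
\end{gather*}
and $\rho_{i\ov j}=\Ric(h)_{i\ov j}+(\DD\theta)_{i\ov j}$. The torsion of $g$ and its trace are $T^0$ and $\theta^0$. Since $\gamma$ is closed,
\begin{equation}\label{TB}
T_{ik\ov l}=T^0_{ik\ov l}+\de_{\ov l}B_{ik}.
\end{equation}
We integrate by parts using
\begin{equation}\label{div}
\de_i(V^i\det h)=(\nabla_iV^i+\theta_iV^i)\det h.
\end{equation}
For a $\db$-closed $(2,1)$-form $\eta$, such as $T$ or $T^0$, we have
\begin{equation}\label{dbar}
\nabla_{\ov j}\eta_{ik\ov l}-\nabla_{\ov l}\eta_{ik\ov j}=-\ov{T^m_{jl}}\,\eta_{ik\ov m}.
\end{equation}

The following identities are well known.

\begin{lemma}\label{bianchi}
We have $S-Q=\rho$, $\ \tr_h\DD\theta=-|T|^2$, and $\nabla_mT^m_{ik}=-(\de\theta)_{ik}$.
\end{lemma}

\begin{proof}
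From $\nabla_{\ov j}T_{ik\ov l}=R_{k\ov ji\ov l}-R_{i\ov jk\ov l}$ we get $R_{k\ov ji\ov k}=\Ric(h)_{i\ov j}+\de_{\ov j}\theta_i$. The trace over $k,l$ of \eqref{dbar} with $\eta=T$ reads
$$-\Ric(h)_{i\ov j}+R_{k\ov ji\ov k}+R_{i\ov kk\ov j}-S_{i\ov j}=-Q_{i\ov j}.$$
This is the first identity, and its trace is the second. The trace of the $(3,0)$ part of the first Bianchi identity is $\nabla_mT^m_{ik}+\nabla_i\theta_k-\nabla_k\theta_i+T^r_{ik}\theta_r=0$, which is the third.
\end{proof}

We measure the size of $\gamma$ by
$$\tau=\tr_hg,\quad N=\tr_gh+\tau+g^{i\ov j}h^{k\ov l}B_{ik}\ov{B_{jl}},\quad w=\log(1+\tau),\quad v=\log N.$$
Note that $N\geq 2n$, and that a bound on $N$ bounds $h$, $h^{-1}$ and $B$. For a function $u$ of $(x,\gamma(x))$ put $A_u^{i\ov j}=-\de u/\de h_{i\ov j}$. Then
$$A_w^{i\ov j}=e^{-w}P^{i\ov j},\quad\text{where } P^{i\ov j}=h^{i\ov l}g_{k\ov l}h^{k\ov j},$$
and we have $0\leq A_w\leq h^{-1}$ and $-h^{-1}\leq A_v\leq h^{-1}$.

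The next lemma is a form of the Schwarz lemma for generalized metrics of Streets \cite{St1} and Garcia-Fernandez-Jordan-Streets \cite{GJS}, which builds on \cite{Bi}.

\begin{lemma}\label{schwarz}
There are a constant $K$, depending only on $(M,g)$, and a function $\GG\geq0$ with the following property. If at some point $\rho=\chi(g-h)+\rho'$ and $\de\theta=-\chi B+\beta$ for a number $\chi\geq0$, then at that point
\begin{align}
\Delta w&\geq\chi\,\frac{\tau^2/n-\tau}{1+\tau}+A_w\cdot\rho'-K\tau,\label{Dw}\\
\Delta v&\geq\GG+\chi\Big(1-\frac{2n}N\Big)+A_v\cdot\rho'-|\beta|-K\tau.\label{Dv}
\end{align}
Moreover $|\nabla^{1,0}A_v|\leq C_n(\sqrt{\GG}+|T|)$.
\end{lemma}

\begin{proof}
On each chart of a finite cover fix a skew $B^0$ with $\de_{\ov l}B^0_{ik}=T^0_{ik\ov l}$. Given a holomorphic vector field $X$ and a holomorphic $1$-form $\xi$, put
$$\zeta_k=\xi_k+X^i(B^0_{ik}+B_{ik}),\qquad\sigma=(X,\zeta),\qquad|\sigma|^2=|X|^2+|\zeta|^2.$$
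This defines a Hermitian metric $G$ on the bundle of pairs $(X,\xi)$. If $G_0$ is the metric obtained for $\gamma=0$, then $N=\tr_{G_0}G$.

By \eqref{TB}, $\de_{\ov l}\zeta_k=X^iT_{ik\ov l}$. Using the third identity of Lemma \ref{bianchi},
\begin{align*}
\Delta|X|^2&=|\nabla^{1,0}X|^2-S_{i\ov j}X^i\ov{X^j},\\
\Delta|\zeta|^2&=|\nabla^{1,0}\zeta|^2+Q_{i\ov j}X^i\ov{X^j}+S_{i\ov j}\ov{\zeta_i}\zeta_j
+2\re\big((\nabla_lX^i\,T_{ik\ov l}-X^i(\de\theta)_{ik})\ov{\zeta_k}\big).
\end{align*}
Define $\nabla^G_l\sigma=(\nabla_lX^i+\ov{T_{ik\ov l}}\,\zeta_k,\ \nabla_l\zeta_k)$. Then $\de_l\langle\sigma,\sigma'\rangle=\langle\nabla^G_l\sigma,\sigma'\rangle$ for any two such sections. Completing the square and using $S-Q=\rho$,
\begin{equation}\label{bochner}
\Delta|\sigma|^2=|\nabla^G\sigma|^2+\rho_{i\ov j}(\ov{\zeta_i}\zeta_j-X^i\ov{X^j})-2\re\big(X^i(\de\theta)_{ik}\ov{\zeta_k}\big).
\end{equation}

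Near the given point choose a holomorphic frame $\sigma_1,\dots,\sigma_{2n}$ which is $G_0$-orthonormal up to $O(|z|^2)$, with uniform bounds. Up to $O(|z|^2)$ we have
$$N=\sum_a|\sigma_a|^2,\qquad NA_v^{i\ov j}=\sum_a(\ov{\zeta_{a,i}}\zeta_{a,j}-X_a^i\ov{X_a^j}),$$
and at the point $\Delta N\geq\sum_a\Delta|\sigma_a|^2-K\tau N$. There we set
$$\GG=\frac1N\sum_a|\nabla^G\sigma_a|^2-|\de v|^2=\frac1N\sum_a|\nabla^G\sigma_a-\de v\otimes\sigma_a|^2,$$
which does not depend on the frame. Differentiate the formula for $A_v$. The tensors $\nabla_lX_a-v_lX_a$ and $\nabla_l\zeta_a-v_l\zeta_a$ are the components of $\nabla^G_l\sigma_a-v_l\sigma_a$ up to $O(|T||\sigma_a|)$, while $\nabla_l\ov{X_a}=0$ and $\nabla_l\ov{\zeta_a}=O(|T||\sigma_a|)$. The bound for $\nabla^{1,0}A_v$ follows.

Now sum \eqref{bochner} over $a$. We may assume that at the point the $\sigma_a$ are $(e_a,\iota_{e_a}B)$ and $(0,e^a)$, for a $g$-unitary basis $e_a$ with dual basis $e^a$. Let $\lambda_i$ be the eigenvalues of $h$ with respect to $g$. The coefficient of $\chi$ in the sum is at least
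$$\sum_i(\lambda_i-1+\lambda_i^{-2}-\lambda_i^{-1})+g^{i\ov j}h^{k\ov l}B_{ik}\ov{B_{jl}}\geq N-2n.$$
This proves \eqref{Dv}. Applying \eqref{bochner} in the same way to $n$ sections with $X=0$ gives $\Delta\tau\geq|\de\tau|^2/\tau+P\cdot\rho-K\tau^2$. Since $P\cdot(g-h)\geq\tau^2/n-\tau$, we get \eqref{Dw}.
\end{proof}

\begin{remark}\label{flat}
If $g$ is a constant metric on $\mathbb{C}^n$ we can use $B^0=0$ and constant frames. Then $K=0$. For $u=w$ or $v$, \eqref{bochner} shows that $\Delta u-A_u\cdot\rho$ is a linear function of $\de\theta$ plus a quadratic function of $D\gamma$, with coefficients smooth in $\gamma$. Also $\GG+|\de v|^2\geq c|D\gamma|^2$, with $c>0$ depending on a bound for $N$, because the matrix $\langle\sigma_a,\sigma_b\rangle$ determines $h$ and $B$ smoothly.
\end{remark}

The Hodge star of $h$ takes $\omega_0\wedge\omega^{n-2}/(n-2)!$ to the positive form $\tau\omega-\omega_0$. Raising indices, $\tau h^{-1}-P>0$, so
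\begin{equation}\label{star}
h^{-1}-A_w\geq e^{-w}h^{-1}.
\end{equation}
The same tensor appears in the divergence of $A_w$.

\begin{lemma}\label{divA}
Let $\nu_k=h^{i\ov l}T^0_{ki\ov l}$. Then, with constants depending only on $n$,
$$\nabla_iA_w^{i\ov j}=(h^{i\ov j}-A_w^{i\ov j})w_i-e^{-w}h^{k\ov j}\nu_k+O(|T|),\qquad h^{k\ov j}\de_{\ov j}\nu_k=O(|T||T^0|).$$
\end{lemma}

\begin{proof}
Since $\nabla_ig_{k\ov l}-\nabla_kg_{i\ov l}=T^0_{ik\ov l}-T^m_{ik}g_{m\ov l}$, we have $\nabla_iP^{i\ov j}=h^{k\ov j}(\tau_k-\nu_k)+O(\tau|T|)$. This gives the first formula. In $h^{k\ov j}h^{i\ov l}\nabla_{\ov j}T^0_{ki\ov l}$ we may skew-symmetrize in $j$ and $l$, so the second follows from \eqref{dbar}.
\end{proof}

\section{Volume estimate}\label{volume}

This section contains the proof of (i) $\Rightarrow$ (ii).

\begin{theorem}\label{thmvol}
Suppose that $H_{\omega_0}=db$ for a real $2$-form $b$. Then every metric $\omega$ in the Aeppli class of $\omega_0$ satisfies
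$$\int_M\omega^n\leq\int_M|e^b|^2_{\omega_0}\,\omega_0^n,\qquad\text{where } e^b=1+b+\tfrac12b\wedge b+\cdots.$$
\end{theorem}

Let $\omega$ be any pluriclosed metric, and put $H=H_\omega$ and $dV=\omega^n/n!$. The operator $d_H=d+H\wedge$ on complex forms of mixed degree has square zero. Let $\mathbb{H}(\omega)$ be its cohomology. The Laplacian $-(d_H-d_H^*)^2$ is elliptic, so each class has a unique harmonic representative, and the harmonic forms are the kernel of $d_H-d_H^*$. The norm of a class is the $L^2$ norm of this representative. It is the least $L^2$ norm of any representative.

Write locally $\omega=\mn\sum e^j\wedge\ov{e^j}$, with $|e^j|=1$ and dual frame $e_j$. Define
$$a_j=e^{\mn\omega}\,\iota_{\ov{e_j}}\,e^{-\mn\omega}=\iota_{\ov{e_j}}-e^j\wedge,\qquad \mathsf N=\frac12\sum_ja_j^*a_j.$$
The $a_j$ anticommute with each other, and $a_ja_k^*+a_k^*a_j=2\delta_{jk}$. Hence the self-adjoint endomorphism $\mathsf N$ has eigenvalues $0,\dots,n$. The sum of its eigenspaces with eigenvalue at most $q$ consists of the forms killed by all products of $q+1$ of the $a_j$, so it equals
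$$F_q(\omega)=e^{\mn\omega}\wedge\bigoplus_{r\leq q}\Lambda^{*,r}.$$
Let $L=\omega\wedge$ and $\Lambda=L^*$, and let $\mathsf J$ be multiplication by $r-k$ on $(k,r)$-forms. Expanding the definition,
$$2\mathsf N=n+\mathsf J-\mn L+\mn\Lambda.$$

The next two lemmas belong to Cavalcanti's Hodge theory \cite{Ca} (see also \cite{Gu2}). We include short proofs.

\begin{lemma}\label{commute}
$\mathsf N$ commutes with the orthogonal projection onto harmonic forms.
\end{lemma}

\begin{proof}
Put $\mathsf t=[\Lambda,\de\omega\wedge]$. The Hermitian commutation relations \cite[VI.6.8]{De} are
$$[\Lambda,\de]=\mn(\db+\ov{\mathsf t})^*,\qquad[\Lambda,\db]=-\mn(\de+\mathsf t)^*.$$
Therefore
\begin{gather*}
[\mathsf J,d_H]=\db-\de-\mn\,d\omega\wedge,\qquad[-\mn L,d_H]=\mn\,d\omega\wedge,\\
[\mn\Lambda,d_H]=(\de+\mathsf t)^*-(\db+\ov{\mathsf t})^*+\ov{\mathsf t}-\mathsf t.
\end{gather*}
Adding, $[2\mathsf N,d_H]=R-R^*$ with $R=\db+\ov{\mathsf t}-\de-\mathsf t$. Taking adjoints gives $[2\mathsf N,d_H^*]=R-R^*$ as well. So $\mathsf N$ commutes with $d_H-d_H^*$ and preserves its kernel. As $\mathsf N$ is self-adjoint, the lemma follows.
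\end{proof}

Let $\vp\mapsto\vp^t$ reverse the order of wedge products, so that it is $(-1)^{k(k-1)/2}$ in degree $k$. Let $(\vp,\psi)$ be the top degree part of $\vp^t\wedge\ov\psi$.

\begin{lemma}\label{mukai}
There is a constant $c_n$ of modulus one, depending only on $n$, such that $(\vp,\psi)=c_n\langle(-1)^{\mathsf N}\vp,\psi\rangle\,dV$.
\end{lemma}

\begin{proof}
Define $\Gamma$ by $(\vp,\psi)=\langle\Gamma\vp,\psi\rangle dV$. In each degree $\Gamma$ is the Hodge star up to sign, so it is unitary. If $x$ is wedge product with a real $1$-form, or contraction with a real vector, then $(x\vp,\psi)=(\vp,x\psi)$. In other words $\Gamma x=x^*\Gamma$. Thus for a real $1$-form $e$, the operator $\Gamma$ anticommutes with $e\wedge-\iota_{e^\sharp}$ and commutes with $e\wedge+\iota_{e^\sharp}$.

Operators of the first kind are combinations of the $a_j$ and $a_j^*$, and those of the second kind anticommute with all $a_j$ and $a_j^*$. So $(-1)^{\mathsf N}$ satisfies the same relations as $\Gamma$. These operators generate all endomorphisms of the exterior algebra, hence $\Gamma(-1)^{\mathsf N}$ is a scalar.
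\end{proof}

By Stokes' theorem $\int_M(d_H\vp,\psi)=-\int_M(\vp,d_H\psi)$. Hence $\mathcal H=c_n^{-1}\int_M(\cdot,\cdot)$ is a Hermitian form on $\mathbb{H}(\omega)$. Let $\mathbb{F}_q(\omega)\subset\mathbb{H}(\omega)$ be the space of classes having a representative in $F_q(\omega)$.

\begin{lemma}\label{isometry}
Let $\omega=\omega_0+\mn(\de\ov\alpha-\db\alpha)$ be positive, and put $\beta=\db\alpha+\de\ov\alpha$. Then wedge product with $e^\beta$ is an isometry from $\mathbb{H}(\omega)$ to $\mathbb{H}(\omega_0)$.
\end{lemma}

\begin{proof}
We first note that $\mathcal H$ and the filtration $\mathbb{F}_q$ determine the norm. Let $\mathbb{H}_q$ be the space of harmonic forms on which $\mathsf N=q$. By Lemma \ref{commute}, $\mathbb{F}_q=\mathbb{H}_0\oplus\dots\oplus\mathbb{H}_q$. By Lemma \ref{mukai} the $\mathbb{H}_q$ are $\mathcal H$-orthogonal, and $(-1)^q\mathcal H$ is the $L^2$ inner product on $\mathbb{H}_q$. In particular $\mathbb{H}_q$ is the $\mathcal H$-orthogonal complement of $\mathbb{F}_{q-1}$ in $\mathbb{F}_q$, and the claim follows.

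Next, $H_\omega-H_{\omega_0}=\de\db\alpha+\db\de\ov\alpha=d\beta$. So $e^\beta$ intertwines the two differentials and induces an isomorphism $\mathbb{H}(\omega)\to\mathbb{H}(\omega_0)$. It preserves $\mathcal H$, because $\beta$ is real and $(e^\beta)^t=e^{-\beta}$. Finally,
$$\mn\omega+\beta=\mn\omega_0+2d\alpha-2\de\alpha.$$
Since $\de\alpha$ has type $(2,0)$, this gives $e^\beta F_q(\omega)=e^{2d\alpha}F_q(\omega_0)$. Wedge product with $e^{2d\alpha}$ commutes with $d_H$. It is the identity on cohomology, as $d\alpha\wedge\vp=d_H(\alpha\wedge\vp)$ whenever $d_H\vp=0$. Hence $e^\beta\mathbb{F}_q(\omega)=\mathbb{F}_q(\omega_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmvol}]
On $(2n-1)$-forms $d_H=d$. So the $2n$-forms of integral one define a single class $\mathrm{pt}$, in $\mathbb{H}(\omega)$ and in $\mathbb{H}(\omega_0)$, and $e^\beta\,\mathrm{pt}=\mathrm{pt}$. Using the representative $\omega^n/\int_M\omega^n$ and Lemma \ref{isometry},
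$$\|\mathrm{pt}\|^2_{\omega_0}=\|\mathrm{pt}\|^2_{\omega}\leq\Big(\int_M\frac{\omega^n}{n!}\Big)^{-1}.$$
On the other hand $e^{-b}$ is closed for $d+H_{\omega_0}\wedge$. By Lemma \ref{mukai},
$$1=|\mathcal H(\mathrm{pt},e^{-b})|^2\leq\|\mathrm{pt}\|^2_{\omega_0}\int_M|e^{-b}|^2_{\omega_0}\frac{\omega_0^n}{n!}.$$
Since $|e^{-b}|=|e^b|$, the theorem follows.
\end{proof}

\section{$L^\infty$ estimate}\label{linfty}

We turn to (ii) $\Rightarrow$ (iii). Until the last step of the proof, $\omega_0$ is an arbitrary pluriclosed metric.

Our system depends on a large parameter $p$. Put
$$\ve=p^{-3},\qquad W=w+\ve v,\qquad U=w+\ve W.$$
Let $u_1=1+\log(1+8n)$ and $u_2=u_1+1$. Fix a smooth nondecreasing function $\kappa$ with $\kappa=0$ on $(-\infty,u_1]$ and $\kappa=1$ on $[u_2,\infty)$. Let $\chi_\infty\geq1$ be a large constant depending only on $(M,g)$. Choose a smooth function $\chi$ on $[0,\infty)$ with
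\begin{equation}\label{chi}
\chi=\ve\ \text{ on }[0,u_2/\ve],\qquad\chi=\chi_\infty\ \text{ near }\infty,\qquad0\leq\chi'\leq\ve^3\chi.
\end{equation}
For $s\in[0,1]$ and admissible $\gamma$, define
\begin{equation}\label{defZ}
\psi=sp\,\kappa(U),\qquad f=\psi-\frac12\log\frac{\omega^n}{\omega_0^n},\qquad Z=\theta+\de f,
\end{equation}
and $\chi_s=\chi_\infty^{1-s}\chi(W)^s$. The system is
\begin{equation}\label{system}
\gamma+\DD(\chi_s^{-1}Z)=(1-s)\chi_\infty^{-1}\DD\theta^0.
\end{equation}
We want a solution for $s=1$. The other values of $s$ serve for a degree argument.

For every admissible $\gamma$, \eqref{defZ} and Lemma \ref{bianchi} give
\begin{equation}\label{ident}
\rho_{i\ov j}=\Ric(g)_{i\ov j}-2\psi_{i\ov j}+(\DD Z)_{i\ov j},\quad\de\theta=\de Z,\quad2\Delta f=|T|^2+\tr_h\DD Z.
\end{equation}

\begin{theorem}\label{thmC0}
If $\chi_\infty$ is large, depending only on $(M,g)$, then every smooth admissible solution of \eqref{system} satisfies $N\leq C_p$, with $C_p$ independent of $s$. If $s=0$ then $|\gamma|_g\leq C\chi_\infty^{-1/2}$, with $C$ depending only on $(M,g)$.
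\end{theorem}

\begin{proof}
Consider an open set on which $\chi_s=\chi_\infty$ and $\psi$ is constant. There $\DD Z=-\chi_\infty\gamma+(1-s)\DD\theta^0$. By \eqref{ident}, Lemma \ref{schwarz} applies with $\chi=\chi_\infty$ and $|\rho'|+|\beta|\leq C\tau$. So
\begin{equation}\label{mp}
\Delta w\geq\chi_\infty\frac{\tau^2/n-\tau}{1+\tau}-C\tau,\qquad\Delta v\geq\chi_\infty\Big(1-\frac{2n}N\Big)-C\tau,
\end{equation}
where $C$ depends only on $(M,g)$. If also $N\geq8n$ and $\chi_\infty$ is large, then
$$\Delta\Big(v+\frac w2\Big)\geq\chi_\infty\Big(\frac14+\frac{\tau^2}{2n(1+\tau)}\Big)-2C\tau>0.$$
All these conditions hold where $N$ exceeds a constant depending on $p$, since $W\geq\ve v$ and $U\geq\ve^2v$. Hence $N$ is bounded at a maximum point of $v+w/2$, and therefore everywhere.

If $s=0$ then \eqref{mp} holds on all of $M$. At a maximum of $w$ it gives $\tau\leq2n$, for $\chi_\infty$ large. At a maximum of $v$ it then gives $N-2n\leq C/\chi_\infty$. This proves the last claim, because $N-2n=\sum(\lambda_i+\lambda_i^{-1}-2)+g^{i\ov j}h^{k\ov l}B_{ik}\ov{B_{jl}}$.
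\end{proof}

\section{First order estimate}\label{foe}

In this section $p$ is large and fixed. Except in Lemma \ref{key}, constants may depend on it.

\begin{theorem}\label{thmC1}
Smooth admissible solutions of \eqref{system} are bounded in $C^1(M,g)$, and hence in every $C^k(M,g)$, uniformly in $s\in[0,1]$.
\end{theorem}

We will deduce this by blow-up from the following Liouville theorem.

\begin{theorem}\label{liouville}
Let $g$ be a constant metric on $\mathbb{C}^n$ and let $s\in[0,1]$. If $\gamma$ is a smooth admissible form on $\mathbb{C}^n$ with $\sup N<\infty$ and $Z=0$, then $\gamma$ has constant coefficients.
\end{theorem}

First we check ellipticity. Since $A_U=(1+\ve)A_w+\ve^2A_v\geq-\ve^2h^{-1}$, for large $p$ we have
\begin{equation}\label{ell}
h^{-1}+2sp\,\kappa'(U)A_U\geq\tfrac12h^{-1}.
\end{equation}

\begin{lemma}\label{symbol}
The linearizations of the operators $\gamma\mapsto(d\gamma,Z)$ and $\gamma\mapsto(Dd\gamma,\DD Z)$ have injective principal symbols.
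\end{lemma}

\begin{proof}
Let $\xi+\ov\xi\neq0$ be a real covector and let $\dot\gamma$ be in the kernel of either symbol. Since $(\xi+\ov\xi)\wedge\dot\gamma=0$, we have $\dot h_{i\ov j}=\alpha_i\ov{\xi_j}+\xi_i\ov{\alpha_j}$ and $\dot B=\xi\wedge\alpha$ for some $\alpha$. The symbol of $Z$ is
$$\dot Z=\langle\alpha,\xi\rangle\xi-|\xi|^2\alpha+\dot f\xi,$$
where $\dot f$ is real. In both cases $\dot Z\in\mn\,\mathbb{R}\,\xi$. As $\langle\dot Z,\xi\rangle=\dot f|\xi|^2$, we get $\dot f=0$ and $\dot Z=0$. So $\alpha$ is a multiple of $\xi$. Then $\dot B=0$ and $\dot h_{i\ov j}=t\xi_i\ov{\xi_j}$ with $t$ real, and
$$0=-2\dot f=t\,(h^{i\ov j}+2sp\kappa'A_U^{i\ov j})\xi_i\ov{\xi_j}.$$
By \eqref{ell}, $t=0$.
\end{proof}

The interior $L^q$ and Schauder estimates hold for systems with injective symbol, as one sees by freezing coefficients and composing with the adjoint.

\begin{proof}[Proof of Theorem \ref{thmC1}, assuming Theorem \ref{liouville}]
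We begin with a Morrey bound for $Z$. By \eqref{div}, for every $(1,0)$-form $\beta$,
\begin{equation}\label{weak}
2\re\int_M\langle Z,\beta\rangle e^f\omega^n=-\int_M(\tr_h\DD\beta)\,e^f\omega^n.
\end{equation}
Let $\alpha=\chi_s^{-1}Z$. By \eqref{system} and Theorem \ref{thmC0}, $\DD\alpha$ is bounded. Taking $\beta=\alpha$ then bounds $\alpha$ in $L^2$.

By the $L^q$ estimates of Hodge theory, the bounded exact form $\DD\alpha$ has a bounded primitive. So on coordinate balls $\alpha=\alpha_0+\mn\de u$, with $\alpha_0$ bounded and $u$ real and bounded in $W^{1,2}$. Now take $\beta=\mn\de\eta$ in \eqref{weak}, for real test functions $\eta$, so that $\DD\beta=0$. We find that $u$ solves a scalar equation $\mathrm{div}(a\,Du)=\mathrm{div}\,a_0$, with $a$ uniformly elliptic and $a,a_0$ bounded. By the De Giorgi-Nash theorem \cite[Theorem 8.24]{GT}, $u$ is locally bounded in $C^\delta$ for some $\delta\in(0,1)$. Caccioppoli's inequality gives
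\begin{equation}\label{morrey}
\int_{B_r}|Z|^2\leq Cr^{2n-2+2\delta}
\end{equation}
on all small balls.

In coordinates, \eqref{system} and $Dd\gamma=0$ form a system
$$\mathcal L(x,s,\gamma)D^2\gamma=\mathcal R(x,s,\gamma,D\gamma),\qquad|\mathcal R|\leq C(1+|D\gamma|^2),$$
whose symbol is injective by Lemma \ref{symbol}. Suppose there are solutions $\gamma_j$, with parameters $s_j\to s$, such that the maximum $L_j$ of $|\nabla^g\gamma_j|_g$ tends to infinity. We may assume it is attained at points $x_j\to x$. In a chart around $x$, let $\hat\gamma_j(z)$ be the form whose coefficients are those of $\gamma_j$ at $x_j+z/L_j$.

The $\hat\gamma_j$ are closed, uniformly bounded and uniformly Lipschitz. By the rescaled system they are bounded in $W^{2,q}_{\mathrm{loc}}$ for all $q<\infty$. A subsequence converges in $C^1_{\mathrm{loc}}(\mathbb{C}^n)$ to a form $\hat\gamma$ with $D\hat\gamma(0)\neq0$. It is admissible for the constant metric $g(x)$, with $N$ bounded. By \eqref{morrey}, the forms $\hat Z_j$ associated to $\hat\gamma_j$ satisfy $\int_{B_R}|\hat Z_j|^2\leq C_RL_j^{-2\delta}$. Hence $\hat\gamma$ solves $Z=0$, and it is smooth by Lemma \ref{symbol}. This contradicts Theorem \ref{liouville}.

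So the solutions are bounded in $C^1$. The $L^q$ and Schauder estimates give the higher order bounds.
\end{proof}

The next lemma controls the terms coming from $\psi$. It will be used again in Section \ref{integral}. Put
$$\phi(t)=2-\frac1{1+t},\qquad\hat\kappa(t)=-\int_t^\infty e^{-r}\kappa'(r)\,dr.$$
From now on $\phi,\phi'$ are evaluated at $\ve W$, and $\kappa',\hat\kappa$ at $U$.

\begin{lemma}\label{key}
There are $c,C>0$ depending only on $n$ such that, for $p$ large, every admissible $\gamma$ satisfies
\begin{multline*}
2\re\big(\nabla_i(\phi A_W^{i\ov j})\psi_{\ov j}\big)+\frac\ve2\big(\phi'|\de W|^2+\GG\big)\\
\geq sp\Big(c\kappa'|\de U|^2-C|T|^2-2\phi e^{\ve W}\re\langle\nu,\de\hat\kappa\rangle\Big).
\end{multline*}
\end{lemma}

\begin{proof}
This is clear where $\kappa'=0$. Elsewhere $w\leq u_2$ and $\ve W\leq u_2$, so $\phi'\geq c$. Use $A_W=A_w+\ve A_v$ and $\de w=\de U-\ve\de W$. Lemmas \ref{schwarz} and \ref{divA}, with \eqref{star}, give
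\begin{multline*}
\re\big(\nabla_i(\phi A_W^{i\ov j})U_{\ov j}\big)\geq e^{-u_2}|\de U|^2-\phi e^{-w}\re\langle\nu,\de U\rangle\\
-C\big(|T|+\ve\sqrt{\GG}+\ve|\de W|\big)|\de U|.
\end{multline*}
Multiply by $2sp\kappa'$, note that $e^{-w}\kappa'\de U=e^{\ve W}\de\hat\kappa$, and apply Young's inequality. The error $Cp\ve^2(\GG+|\de W|^2)$ is absorbed because $p\ve=p^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
Here $K=0$ and $\nu=0$. By \eqref{ident}, and Lemma \ref{schwarz} with $\chi=0$,
\begin{equation}\label{subs}
2\Delta f=|T|^2,\qquad\Delta w+2A_w^{i\ov j}\psi_{i\ov j}\geq0,\qquad\Delta v+2A_v^{i\ov j}\psi_{i\ov j}\geq\GG.
\end{equation}
Put $\mu=e^f\det h$. Since $Z=0$, \eqref{div} gives $\de_i(\mu V^i)=\mu\nabla_iV^i$ for every $V$. Let $\mathcal K$ be the closed convex hull of the values of $\gamma$. It is a compact set of admissible constant forms. All balls below are centered at the origin.

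\medskip\noindent
\textbf{Step 1.} We claim that for all $r>0$ and $\gamma_*\in\mathcal K$,
\begin{equation}\label{cacc}
\int_{B_{r/2}}|D\gamma|^2\leq\frac C{r^2}\int_{B_r}|\gamma-\gamma_*|^2.
\end{equation}
For $u=W$ or $v$ let $V_u^i=h^{i\ov j}u_{\ov j}+2A_u^{i\ov j}\psi_{\ov j}$. By \eqref{subs} and Lemma \ref{key},
$$\re\nabla_i(\phi V_W^i)\geq c|\de\psi|^2-C|T|^2.$$
By \eqref{subs} and Remark \ref{flat},
$$\re\nabla_i(NV_v^i)\geq N(\GG+|\de v|^2)-C|D\gamma||\de\psi|\geq c|D\gamma|^2-C|\de\psi|^2.$$
So for suitable constants $C_1,C_2$ the field $V^i=\mu(NV_v^i+C_1\phi V_W^i+C_2h^{i\ov j}f_{\ov j})$ satisfies
\begin{equation}\label{divV}
\re\de_iV^i\geq c|D\gamma|^2.
\end{equation}

Write $V^i=\mathcal A^i(\gamma)D\gamma$ and $Z=\mathcal Z(\gamma)D\gamma$. For an arbitrary admissible $\eta$, whether or not it solves $Z=0$, Remark \ref{flat} and \eqref{ident} give an identity
$$\re\de_i(\mathcal A^i(\eta)D\eta)=\mathcal B(\eta)D(\mathcal Z(\eta)D\eta)+\mathcal Q(\eta)(D\eta,D\eta)$$
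with smooth coefficients. Insert $\eta=\gamma_*+t(\gamma-\gamma_*)$ and differentiate at $t=0$. Since $\mathcal Z(\gamma)D\gamma=0$, we obtain
$$\re\de_i(\mathcal A^i(\gamma_*)D\gamma)=\mathcal B(\gamma_*)D\big((\mathcal Z(\gamma_*)-\mathcal Z(\gamma))D\gamma\big).$$
Thus the left side of \eqref{divV} is the divergence of a field bounded by $C|\gamma-\gamma_*||D\gamma|$. Multiplying by the square of a cutoff function and integrating proves \eqref{cacc}.

\medskip\noindent
\textbf{Step 2.} Let $\Phi(r)$ be the average over $B_r$ of $|\gamma-\gamma_r|^2$, where $\gamma_r\in\mathcal K$ is the average of $\gamma$ over $B_r$. We claim that $\Phi(R_j)\to0$ for some sequence $R_j\to\infty$.

The forms $\gamma^R$ with coefficients $\gamma(Rz)$ also satisfy the hypotheses of the theorem. By \eqref{cacc}, along a sequence $R_j\to\infty$ they converge almost everywhere, and weakly in $W^{1,2}_{\mathrm{loc}}$, to a form $\gamma^\infty$ with values in $\mathcal K$.

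By \eqref{subs}, $f$ is a bounded subsolution for $\Delta$. Also
$$(h^{i\ov j}+2sp\kappa'A_U^{i\ov j})U_{i\ov j}\geq-C|\de U|^2.$$
By \eqref{ell}, $e^{C'U}$ is then a bounded subsolution of a uniformly elliptic operator, for $C'$ large. For any such subsolution $u$, the weak Harnack inequality \cite[Theorem 9.22]{GT} gives, for some $q>0$,
$$\Big(\frac1{|B_R|}\int_{B_R}(\sup_{\mathbb{C}^n}u-u)^q\Big)^{1/q}\leq C\inf_{B_R}(\sup_{\mathbb{C}^n}u-u)\to0\quad\text{as }R\to\infty.$$
So the functions $f$ and $U$ of $\gamma^\infty$ are constant. By \eqref{defZ}, $\det h^\infty$ is constant.

For a test function $\eta\geq0$, the quantities associated to $\gamma^R$ satisfy
$$\int\eta|T|^2\mu=2\int(f-\sup f)\,\mu\,\Delta\eta\to0.$$
Hence $\omega^\infty$ is closed. By \eqref{TB} the bounded form $B^\infty$ is holomorphic, and so constant.

On $B_R$ we can now write $h^\infty_{i\ov j}=u_{i\ov j}$, with $|u|\leq CR^2$ and $u\in W^{2,q}_{\mathrm{loc}}$ for all $q<\infty$. The function $u$ solves $\inf_aa^{i\ov j}u_{i\ov j}=n(\det h^\infty)^{1/n}$, where $a$ runs over a large fixed compact set of positive Hermitian matrices of determinant one. This holds almost everywhere, and hence in the viscosity sense. The equation is concave and uniformly elliptic. The Evans-Krylov theorem \cite[Theorem 6.6]{CC} gives $[h^\infty]_{C^\delta(B_{R/2})}\leq CR^{-\delta}$ for some $\delta>0$. Letting $R\to\infty$, we see that $\gamma^\infty$ is constant, which proves the claim.

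\medskip\noindent
\textbf{Step 3.} We claim there are $t\in(0,\frac14)$ and $\Phi_0>0$ such that
\begin{equation}\label{decay}
\Phi(r)\leq\Phi_0\quad\Longrightarrow\quad\Phi(tr)\leq\tfrac12\Phi(r).
\end{equation}
For $\gamma_*\in\mathcal K$ consider the linear system $d\eta=0$, $\mathcal Z(\gamma_*)D\eta=0$ on $B_{1/2}$. By Lemma \ref{symbol}, its solutions with $\int|\eta|^2\leq|B_1|$ satisfy $|D\eta|\leq C_3$ on $B_{1/4}$, uniformly in $\gamma_*$. Fix $t$ with $C_3^2t^2<\frac12$.

If no $\Phi_0$ works, there are radii $r_j$ with $0<\Phi(r_j)\to0$ and $\Phi(tr_j)>\frac12\Phi(r_j)$. Put $\eta_j=(\gamma^{r_j}-\gamma_{r_j})/\sqrt{\Phi(r_j)}$. By \eqref{cacc}, a subsequence converges to some $\eta$ weakly in $W^{1,2}(B_{1/2})$ and strongly in $L^2(B_{1/2})$. We may also assume $\gamma_{r_j}\to\gamma_*$. Then $\mathcal Z(\gamma^{r_j})\to\mathcal Z(\gamma_*)$ in $L^2(B_1)$, and $\mathcal Z(\gamma^{r_j})D\eta_j=0$, so $\eta$ solves the linear system. It follows that $\lim\Phi(tr_j)/\Phi(r_j)\leq C_3^2t^2$, a contradiction.

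\medskip
For large $j$, Step 2 and \eqref{decay} give $\Phi(t^kR_j)\leq\Phi(R_j)$ for all $k\geq0$. Hence for each fixed $r$ we have $\Phi(r)\leq t^{-2n}\Phi(R_j)\to0$, and $\gamma$ is constant.
\end{proof}

\section{Integral estimate}\label{integral}

The bounds obtained so far depend on $p$. In this section $\gamma$ is a smooth admissible solution of \eqref{system} with $s=1$, and all constants are independent of $p$.

Write $\chi=\chi(W)$ and $\ell=\chi'(W)/\chi(W)\in[0,\ve^3]$. The system says that
$$(\DD Z)_{i\ov j}=\chi(g-h)_{i\ov j}+\ell(Z_iW_{\ov j}+W_i\ov{Z_j}),\qquad\de Z=-\chi B+\ell\,\de W\wedge Z.$$
By \eqref{ident} and Lemma \ref{schwarz}, there is $C_0\geq1$ such that
\begin{align}
\Delta f&=\tfrac12|T|^2+\tfrac12\chi(\tau-n)+\ell\,\re\langle Z,\de W\rangle,\label{eqf}\\
\Delta W&\geq\ve\GG-2A_W^{i\ov j}\psi_{i\ov j}-C_0\tau-\chi-C_0\ell|Z||\de W|.\label{eqW}
\end{align}
Let $a=(8C_0\chi_\infty e^{\chi_\infty})^{-1}$, and define $F$ by $F(0)=0$ and $F'(t)=a\chi(t)e^{\chi(t)}\phi(\ve t)$. Then $y=F'(W)$ satisfies
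\begin{equation}\label{y}
a\ve\leq y\leq\frac{\min(\chi,1)}{4C_0}.
\end{equation}
We will work with the function and volume form
$$Y=f+F(W),\qquad m=e^{2Y}\omega^n=e^{2\psi+2F(W)}\omega_0^n\geq\omega_0^n.$$

\begin{theorem}\label{thmint}
For all large $p$,
$$\int_M\Big(\frac1\ve\big(|T|^2+|\de Y|^2\big)+p\,\kappa'|\de U|^2+1\Big)m\leq C.$$
\end{theorem}

The main step is the following.

\begin{lemma}\label{lemint}
For large $p$, the integral in Theorem \ref{thmint} is at most $C\II$, where
$$\II=\frac1\ve\int_{\{\tau\leq8n\}}\chi\,m.$$
\end{lemma}

\begin{proof}
Put $E=\theta+2\de Y$ and $Z_1=\theta+\de Y=\frac12(\theta+E)$. Integrating by parts with \eqref{div}, and using $\tr_h\DD\theta=-|T|^2$, we have
$$\frac12\int_M|T|^2m=\re\int_M\langle E,\theta\rangle m,\qquad\int_M\Delta Y\,m=-\re\int_M\langle E,\de Y\rangle m.$$
Since $2\de Y=E-\theta$, these combine to give
\begin{equation}\label{coercive}
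\int_M\Big(\frac12|T|^2-\Delta Y\Big)m=\int_M\Big(\frac14|T|^2+\frac12|E|^2\Big)m.
\end{equation}

Next we estimate $\Delta Y=\Delta f+y\Delta W+F''|\de W|^2$ from below, using \eqref{eqf}, \eqref{eqW} and
$$F''(W)=\ell(1+\chi)y+a\chi e^\chi\ve\phi'.$$
Since $Z=Z_1-y\de W$, by \eqref{y} the terms containing $\ell$ add up to at least
$$\ell\Big(\frac12y\chi|\de W|^2-2|Z_1||\de W|\Big)\geq-\frac{2\ell}{y\chi}|Z_1|^2\geq-C\ve|Z_1|^2.$$
Using \eqref{y} again for the terms $C_0y\tau$ and $y\chi$, we obtain
\begin{equation}\label{DY}
\Delta Y-\frac12|T|^2\geq\chi\Big(\frac\tau4-\frac n2-\frac14\Big)-C\ve|Z_1|^2+a\chi e^\chi\Xi,
\end{equation}
where
$$\Xi=\ve(\phi'|\de W|^2+\GG)-2\phi A_W^{i\ov j}\psi_{i\ov j}.$$

Let $\Omega=\{U\leq u_2\}$. Outside $\Omega$ the function $\psi$ is constant, $\hat\kappa=0$ and $\Xi\geq0$. On $\Omega$ we have $\chi=\ve$ and $\phi'\geq c$, and $\tau$, $\ve W$, $|T^0|$ and $|\nu|$ are bounded. By \eqref{div},
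$$-2\int_M\phi A_W^{i\ov j}\psi_{i\ov j}\,m=2\re\int_M\big(\nabla_i(\phi A_W^{i\ov j})+\phi A_W^{i\ov j}E_i\big)\psi_{\ov j}\,m.$$
The term containing $E$ is bounded by $Cp\kappa'|E||\de U|$, and Lemma \ref{key} applies to the other term. For the last term in that lemma, we integrate by parts and use the second formula of Lemma \ref{divA}:
$$\Big|\int_M\phi e^{\ve W}\langle\nu,\de\hat\kappa\rangle m\Big|\leq C\int_\Omega\big(|T|+|E|+\ve|\de W|\big)m.$$
On $\Omega$, Young's inequality gives
\begin{align*}
Cp\ve|\de W|&\leq\tfrac12\ve\phi'|\de W|^2+C'p^{-1},\\
Cp(|T|+|E|)&\leq p^{5/2}(|T|^2+|E|^2)+C'p^{-1/2}.
\end{align*}
Altogether,
$$\int_\Omega\Xi\,m\geq\int_M\Big(cp\kappa'|\de U|^2-Cp^{5/2}(|T|^2+|E|^2)-Cp^{-1/2}\Big)m.$$

Now integrate \eqref{DY} and use \eqref{coercive}. Since $\ve p^{5/2}=p^{-1/2}$ and $\ve\leq\chi$, for large $p$ we get
$$\int_M\Big(\frac18(|T|^2+|E|^2)+c\,\ve p\,\kappa'|\de U|^2+\chi\Big(\frac\tau4-n\Big)\Big)m\leq0.$$
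The lemma follows, because $\tau/4-n\geq n$ where $\tau>8n$, and $\tau/4-n\geq-n$ everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmint}]
We have to bound $\II$. By \eqref{y}, $F(W)\leq W/4$. Consider a point where $\tau\leq8n$. If $W\leq1/\ve$ there, then $U\leq u_1$, so $\psi=0$ and $\chi=\ve$. If $W>1/\ve$, then $\ve^{-1}\chi e^{2\psi}\leq\chi_\infty p^3e^{2p}\leq e^{W/2}$ for large $p$. Hence
\begin{equation}\label{IN}
\II\leq\int_{\{\tau\leq8n\}}e^W\omega_0^n\leq C\int_{\{\tau\leq8n\}}N^\ve\,\omega_0^n.
\end{equation}
Thanks to the exponent $\ve$, a crude bound on $N$ will be enough.

Since $\chi^{-1}y\,\de W=\de u$ for a real function $u$ of $W$, the system can be written
\begin{equation}\label{rewrite}
\gamma=-\DD\alpha+2\mn\de\db u,\qquad\alpha=\chi^{-1}Z_1.
\end{equation}
Let $\mathcal M=\int_M(\tr_gh)\,\omega_0^n$. We have $|Z_1|_g^2\leq(\tr_gh)|Z_1|^2$ and $\omega_0^n\leq m$. So Lemma \ref{lemint} and the Cauchy-Schwarz inequality give
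$$\|\alpha\|_{L^1(g)}\leq C(\II\mathcal M/\ve)^{1/2}.$$
Fix a metric $\omega_G$ with $\de\db\omega_G^{n-1}=0$ \cite{Ga}. Integrating \eqref{rewrite} against $\omega_G^{n-1}$ gives $\mathcal M\leq C+C\|\alpha\|_{L^1(g)}$. Therefore
$$\mathcal M+\|\alpha\|_{L^1(g)}\leq C(1+\II/\ve).$$

Let $\Pi$ be the $L^2(g)$ projection onto holomorphic $2$-forms, and let $\mathsf G$ be the Green operator of the $\db$-Laplacian of $g$. Since $B=-\de\alpha$, we have $|\Pi B|_g\leq C\|\alpha\|_{L^1(g)}$. Moreover
$$B-\Pi B=\mathsf G\db^*\db B=-\mn\,\mathsf G\db^*\de\gamma^{1,1}.$$
The operator $\mathsf G\db^*\de$ is pseudodifferential of order zero, so it is of weak type $(1,1)$. Consequently $\int_M|B|_g^{1/2}\omega_0^n\leq C(1+\II/\ve)^{1/2}$.

On $\{\tau\leq8n\}$ we have $N\leq C(1+\tr_gh+|B|^2_g)$. The integral of $N^{1/4}$ over this set is therefore at most $C(1+\II/\ve)^{1/2}$. By \eqref{IN} and H\"older's inequality,
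$$\II\leq C(1+\II/\ve)^{2\ve}\leq C\ve^{-2\ve}(1+\II)^{1/2}.$$
As $\ve^{-2\ve}$ is bounded, so is $\II$.
\end{proof}

\section{Proof of the Main Theorem}\label{final}

We first solve the system.

\begin{theorem}\label{exist}
If $\chi_\infty$ is large, depending only on $(M,g)$, then for every large $p$ the system \eqref{system} with $s=1$ has a smooth admissible solution.
\end{theorem}

\begin{proof}
Let $\mathcal E^k$ be the Hilbert space of exact real $2$-forms of class $W^{k,2}$, with $k>n+2$. Let $\mathcal U\subset\mathcal E^{k+2}$ be the convex open set of admissible forms. The difference of the two sides of \eqref{system} is a smooth map $\mathcal F:[0,1]\times\mathcal U\to\mathcal E^k$. Its zeros are smooth by elliptic regularity. They form a compact set by Theorems \ref{thmC0} and \ref{thmC1}.

Let $s=0$, so that $\gamma=0$ is a solution. With coefficients frozen at $h=g=(\delta_{ij})$, the principal part of $Z$ on a closed form $\gamma=\DD\alpha$ is
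$$Z_i=-\de_k\de_{\ov k}\alpha_i+\tfrac12\de_i(\de_{\ov k}\alpha_k-\de_k\ov{\alpha_k}).$$
This says that $\mn(\ov Z-Z)=\frac12d^*\gamma$. So on $M$, with $Z'=Z-\theta^0$ and all norms and adjoints taken with respect to $g$,
$$\mn(\ov{Z'}-Z')=\tfrac12d^*\gamma+O\big(|\gamma|+|\gamma||\nabla^g\gamma|\big)$$
for small closed $\gamma$. Pairing the equation $\chi_\infty\gamma+\DD Z'=0$ with $\gamma$ in $L^2$,
$$\chi_\infty\|\gamma\|^2+\tfrac12\|d^*\gamma\|^2\leq C\|d^*\gamma\|\big(\|\gamma\|+\sup|\gamma|\cdot\|\nabla^g\gamma\|\big).$$
We have $\|\nabla^g\gamma\|\leq C(\|d^*\gamma\|+\|\gamma\|)$ as $\gamma$ is closed, and $\sup|\gamma|\leq C\chi_\infty^{-1/2}$ by Theorem \ref{thmC0}. Hence $\gamma=0$ is the only solution when $\chi_\infty$ is large.

The same computation shows that the linearization at $(0,0)$ is injective. Up to a constant factor it is a compact perturbation of the isomorphism $\chi_\infty+\frac12dd^*:\mathcal E^{k+2}\to\mathcal E^k$. So it is invertible.

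By Lemma \ref{symbol}, the linearization of $\mathcal F(s,\cdot)$ has finite dimensional kernel and closed range at every point. Its index is constant on the connected set $[0,1]\times\mathcal U$, so it is Fredholm of index zero. Fredholm maps are locally proper, so $\mathcal F$ is proper on a closed neighborhood of its compact zero set. Smale's mod $2$ degree \cite{Sm} of $\mathcal F(s,\cdot)$ at the value $0$ is therefore defined and independent of $s$. It equals $1$ at $s=0$, so there is a solution at $s=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{thmvol} shows that (i) implies (ii). If $M$ is K\"ahler, then the closed form $\de\omega_0$ is $\de\db$-exact by the $\de\db$-lemma. So (iii) implies (i).

Assume (ii). For each large $p$ take the solution given by Theorem \ref{exist}. Its metric $\omega$ lies in the Aeppli class of $\omega_0$. Define
$$\eta_p=(1-\kappa(U))\frac{e^Y}{1+e^Y}\in[0,1],\qquad\Theta_p=\eta_p^2\,\omega.$$
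We have $\eta_p\leq e^Y$ and $|\de\eta_p|\leq e^Y(|\de Y|+\kappa'|\de U|)$. So Theorem \ref{thmint} gives
\begin{equation}\label{cutoff}
\int_M\eta_p^2\,\omega^n\leq C,\qquad\int_M\big(|\de\eta_p|^2+\eta_p^2|T|^2\big)\omega^n\leq\frac Cp.
\end{equation}

On the support of $\eta_p$ we have $\tau\leq e^{u_2}$. The eigenvalues of $h$ with respect to $g$ therefore satisfy $\lambda_1\geq\dots\geq\lambda_n\geq e^{-u_2}$ there, and
$$\lambda_1+\lambda_1\sqrt{\lambda_2}\leq C\,\frac{\omega^n}{\omega_0^n}.$$
The $g$-norm of a $(2,1)$-form is at most $\lambda_1\sqrt{\lambda_2}$ times its $h$-norm, and $|\de\eta_p|_g^2\leq\lambda_1|\de\eta_p|^2$. From \eqref{cutoff} and the Cauchy-Schwarz inequality we deduce
$$\int_M|\Theta_p|_g\,\omega_0^n\leq C,\qquad\int_M|d\Theta_p|_g\,\omega_0^n\leq\frac C{\sqrt p},\qquad\int_M|\de\eta_p|^2_g\,\omega_0^n\leq\frac Cp.$$
Along a sequence $p\to\infty$, the functions $\eta_p$ converge in $L^2$ to a constant $\eta_\infty$, by the Poincar\'e inequality. We may also assume that the $\Theta_p$ converge weakly. The limit is a closed $(1,1)$-current with
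$$\Theta\geq e^{-u_2}\eta_\infty^2\,\omega_0.$$

It remains to see that $\eta_\infty>0$, and this is where (ii) enters. Since $\int_M\omega^n$ is bounded, we have $\omega^n\leq C\omega_0^n$ on a set of at least half the $\omega_0$-volume of $M$. On that set $Y\geq-\frac12\log(\omega^n/\omega_0^n)\geq-C$. Also
$$\int_Me^{2p\kappa(U)}\omega_0^n\leq\int_Mm\leq C,$$
so the volume of $\{\kappa(U)\geq\frac12\}$ tends to zero. Thus $\eta_p\geq c>0$ on a set of definite volume, and $\eta_\infty>0$.

Hence $\Theta$ is a K\"ahler current. By Demailly-P\u{a}un \cite[Theorem 3.4]{DP}, a compact complex manifold with a K\"ahler current is bimeromorphic to a compact K\"ahler manifold. By Chiose \cite[Theorem 2.2]{Ch}, such a manifold is K\"ahler if it carries a pluriclosed metric. This proves (iii).
\end{proof}

\end{document}
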